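\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ga}{{\mathbb G}_{\bf a}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Syz}{\operatorname{Syz}}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
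\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{{\bf Affineness and vector bundles on contractible smooth schemes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth $\aone$-contractible variety is affine if and only if all vector bundles on it are trivial, provided the base field is uncountable or of positive characteristic. Asok and Doran suggested this dichotomy, and produced non-trivial bundles of large rank on those quotients by unipotent groups that have a suitable smooth closure. We need no group action, no closure, and no finite generation of the ring of regular functions. Over the complex numbers, every non-affine quotient of the kind they consider has non-trivial bundles of every rank at least $2$, which is optimal. Under their original hypotheses, and over any field, each such rank contains families of arbitrarily large dimension.
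\end{abstract}

\section{Introduction}

This note asks whether vector bundles detect affineness among smooth varieties that are contractible in the $\aone$-homotopy category of \cite{MV}. For general smooth varieties they do not, since all vector bundles on $\A^2\setminus 0$ are trivial. We make three points about $\aone$-contractible varieties. First, over almost every field, a non-affine one always has a non-trivial bundle. Second, for complex quotients by unipotent groups such bundles occur already in rank $2$. Third, when the quotient has a smooth closure of the kind described below, rank $2$ bundles vary in arbitrarily large families.

\subsubsection*{Positive results}

Isomorphism classes of rank $r$ vector bundles on a smooth affine variety over a field correspond bijectively to $\aone$-homotopy classes of maps to $BGL_r$. This is due to Morel \cite{Mo}, with extensions by Schlichting \cite{Sc} and by Asok, Hoyois and Wendt \cite{AHW}. So an affine smooth $\aone$-contractible variety has only trivial vector bundles. Line bundles are trivial even without affineness \cite{MV}.

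\subsubsection*{Negative results}

Asok and Doran \cite{AD1} constructed non-affine smooth $\aone$-contractible varieties as bases $Y=X/U$ of torsors with $X$ affine and $U$ split unipotent. Their main theorem in \cite{AD2}, Theorem 1.2(iv), gives non-trivial bundles of all sufficiently large ranks on such a $Y$ under the following condition.
\begin{itemize}
\item[(B)] $Y$ is open in a smooth quasi-affine variety $\overline Y$, and $\overline Y\setminus Y$ has an irreducible component of codimension $\geq 2$.
\end{itemize}
They also found examples of dimension $\geq 6$ with large moduli of bundles of large rank. In Remark 1.4 of that paper they predicted that (B) is unnecessary. They observed that the dichotomy in our abstract would then follow if every smooth $\aone$-contractible variety were a unipotent quotient of affine space. Asok, Doran and Fasel \cite{ADF} later found examples that are not such quotients, so a different route is needed. In low rank, a non-trivial rank $2$ bundle is known on a particular $\aone$-contractible fourfold \cite[Example 5.3.5.4]{AO}. Doran and Yu \cite{DY} constructed large families of rank $n$ bundles on the non-contractible varieties $\A^{n+1}\setminus 0$.

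Call a vector bundle $E$ \emph{stably free} if $E\oplus\O^r$ is trivial for some $r\geq 0$. On a non-affine variety this is stronger than triviality of the class of $E$ in reduced $K_0$.

\begin{thm}\label{thm:main}
Let $Y$ be a smooth $\aone$-contractible variety of dimension $d$ over a field $k$. Suppose $Y$ is not affine.
\begin{itemize}
\item[i)] If $k$ is uncountable, or $k$ has positive characteristic, or $\Gamma(Y,\O_Y)$ is Noetherian, then some vector bundle on $Y$ is not stably free. In particular, $Y$ has non-trivial bundles of all sufficiently large ranks.
\item[ii)] If $k$ is uncountable and algebraically closed, then $Y$ has non-trivial bundles of every rank $\geq d$.
\item[iii)] If $k$ is uncountable and algebraically closed and $Y=X/U$, then $Y$ has non-trivial bundles of every rank $\geq 2$.
\item[iv)] Let $k$ be arbitrary, and suppose $Y=X/U$ satisfies \textup{(B)}. For all $r\geq 2$ and $m\geq 1$ there is a rank $r$ bundle on $Y\times\A^m$ such that, for every field $K\supset k$, its fibers over distinct points of $\A^m(K)$ are non-isomorphic bundles on $Y_K$.
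\end{itemize}
\end{thm}

\begin{cor}\label{cor:main}
Over a field that is uncountable or of positive characteristic, a smooth $\aone$-contractible variety is affine if and only if every vector bundle on it is trivial.
\end{cor}

\begin{rem}
The rank bound in (iii) and (iv) is optimal because $\Pic(Y)=0$. The one case of the dichotomy that we do not settle is that of a countable field of characteristic $0$ with $\Gamma(Y,\O_Y)$ non-Noetherian; see \S\ref{s:comments}.
\end{rem}

\subsubsection*{Boundaries that are not of finite type}

The difficulty is that $A=\Gamma(Y,\O_Y)$ need not be finitely generated. Non-affineness of a quasi-affine variety can then be invisible both analytically and on surfaces, as shown by Neeman \cite{Ne} and Brenner \cite{Br}. We therefore work directly with a local ring $R$ of $\Spec A$ at a point outside $Y$. If all bundles are trivial, contractibility gives a relation in $R$ that is incompatible with symmetric, positive intersection numbers of curves. Most of the paper constructs an approximate version of such numbers when $R$ is not Noetherian.

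Several steps adapt known ideas. The use of syzygy bundles on punctured spectra goes back to Horrocks \cite{Ho}, and the argument in positive characteristic follows the idea of Kunz's regularity criterion \cite{Ku}. Lemma \ref{lem:joint} is modeled on Rees's joint reductions, and Lemma \ref{lem:dim} uses Tougeron's form of Newton's method. Lemma \ref{lem:strong} uses the Zariski--Fujita argument \cite{Fu}. Lemma \ref{lem:tree} is an analogue of the fact that dual graphs of rational surface singularities are trees; compare \cite{Li,FJ}. The last step is an approximate form of the vanishing of the total moment of a tropical curve; compare \cite{Mi}.

\subsubsection*{Conventions and Definitions}

Varieties are integral, separated and of finite type. Writing $Y=X/U$ means that $X\to Y$ is a torsor under a split connected unipotent group $U$ and that $X$ is affine. A vector bundle is \emph{projective} if it is a direct summand of a trivial bundle. Stably free bundles are projective.

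Let $\K_2$ be the Zariski sheaf attached to $K_2$. On smooth varieties its cohomology is computed by the Gersten complex, agrees with Nisnevich cohomology, and is $\aone$-invariant \cite{Qu,Ro}. Hence a smooth $\aone$-contractible variety $Y$ satisfies
\begin{equation}\label{eq:vanish}
\Pic(Y)=0,\qquad H^1(Y,\K_2)=0 .
\end{equation}
Extension of the base field preserves $\aone$-contractibility.

\section{Vector bundles and the boundary}\label{s:boundary}

Let $Y$ be as in Theorem \ref{thm:main}, and put $A=\Gamma(Y,\O_Y)$ and $H=H^1(Y,\O_Y)$. Since $\Pic(Y)=0$, the ring $A$ is factorial, and its prime elements correspond to the prime divisors of $Y$. The complement of any non-empty affine open set is a divisor, hence principal. So $Y$ is quasi-affine, and we regard it as an open subscheme of $\Spec A$. Its complement $Z$ is non-empty, and $d\geq 2$.

For $\p\in Z$ we always write
$$
R=A_\p,\qquad \m=\p R,\qquad \Omega=Y\times_{\Spec A}\Spec R .
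$$
By flat base change, $H^i(\Omega,E)=H^i(Y,E)_\p$ for every bundle $E$ on $Y$. In particular $\Gamma(\Omega,\O)=R$, so $\Omega$ is not affine and projective bundles are trivial on $\Omega$. Localizing instead at points of $Y$ shows that $\Supp H\subset Z$.

For $\xi\in H$ let $0\to\O\to E_\xi\to\O\to 0$ be the corresponding extension. Every extension of $\O_\Omega$ by itself is isomorphic, as a bundle, to the restriction of some $E_\xi$. For example, suppose $a,b,h\in R$ and $a,b$ have no common zero on $\Omega$. Projection to the last coordinate shows that
$$
\Syz(a,b,h)=\ker\bigl((a,b,h):\O_\Omega^3\to\O_\Omega\bigr)
$$
is such an extension. Its sections are the $R$-linear relations among $a,b,h$.

\subsubsection*{The support of $H$}

\begin{lem}\label{lem:support}
If $\Supp H\neq Z$, then $Y$ has a bundle of rank $d$ that is not projective. If $Y=X/U$, then $\Supp H=Z$.
\end{lem}

\begin{proof}
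Suppose $\p\in Z$ and $H_\p=0$. The ideal $\p$ has no zeros on $Y$. By prime avoidance there are $f_0,\dots,f_d\in\p$ with no common zero on $Y$. Let $E$ be the kernel of the resulting surjection $\O^{d+1}\to\O$. Then $H^1(Y,E)_\p$ contains $R/(f_0,\dots,f_d)\neq0$, so $E$ is not projective.

If also $Y=X/U$, then $H^1(\Omega,\ga)=0$ forces the torsor to have a section over $\Omega$. This makes $\Omega$ a closed subscheme of the affine scheme $X\times_{\Spec A}\Spec R$, a contradiction.
\end{proof}

\begin{lem}\label{lem:koszul}
Suppose $\xi$ is non-zero in $H_\p$ and $E_\xi$ is trivial on $\Omega$. Then $\Ann_R(\xi)=(x,y)$, where $x,y\in\m$ have no common zero on $\Omega$ and form a regular sequence.
\end{lem}

\begin{proof}
The inclusion $\O\to E_\xi\cong\O^2$ is a pair $(x,y)$ with no common zero on $\Omega$. The surjection $\O^2\to\O$ is a unit multiple of $(-y,x)$. The cohomology sequence gives $\Ann_R(\xi)=(x,y)$, and this ideal is proper. Finally, $x$ and $y$ are coprime in the factorial ring $R$.
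\end{proof}

\subsubsection*{A consequence of contractibility}

\begin{lem}\label{lem:symbols}
In Lemma \ref{lem:koszul}, suppose moreover that $E_\xi$ is stably free on $Y$. Then there are pairwise non-associate prime elements $f_1,\dots,f_n$ of $R$, including the prime factors of $xy$, units $u_i\in R$, and a skew-symmetric integer matrix $(c_{ij})$, such that
\begin{equation}\label{eq:relation}
u_i\prod_{j\neq i}f_j^{\,c_{ij}}=y^{a_i}\quad\text{in }\Frac(R/f_i)\qquad(1\leq i\leq n).
\end{equation}
Here $a_i$ is the multiplicity of $f_i$ in $x$, and the right side means $1$ if $a_i=0$.
\end{lem}

\begin{proof}
Choose $E_\xi\oplus\O^r\cong\O^{r+2}$. The subbundle $\O\oplus\O^r$ gives a morphism $\iota:Y\to W$, where $W$ is the variety of $(r+2)\times(r+1)$ matrices of maximal rank. Define
$$
\jmath:\A^2\setminus0\to W,\qquad (s,t)\mapsto\begin{pmatrix}s&0\\ t&0\\ 0&I_r\end{pmatrix}.
$$
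The complement $D$ of $W$ in the space $\A^N$ of all matrices is irreducible of codimension $2$. So $H^1(W,\K_2)=H^2_D(\A^N,\K_2)=\Z\cdot[D]$, and similarly $H^1(\A^2\setminus0,\K_2)=\Z\cdot[0]$. The plane used to define $\jmath$ meets $D$ only at its origin, and does so transversally. Hence $\jmath^*$ is bijective on $H^1(-,\K_2)$.

Over $\Omega$ we have $\iota=g\cdot\jmath(x,y)$ with $g\in GL_{r+2}(R)$. After multiplying $y$ by a unit, which does not affect the assertion, we may assume $\det g=1$. Then $g$ is a product of elementary matrices. So $\iota$ and $\jmath(x,y)$ are $\aone$-homotopic on a principal open set $Y_s$ with $s\notin\p$. By \eqref{eq:vanish}, the map $(x,y):Y_s\to\A^2\setminus0$ therefore induces zero on $H^1(-,\K_2)$.

Consequently the \v Cech cocycle $\{x,y\}$ is a coboundary. That is, $\{x,y\}=\eta-\eta'$ with $\eta\in\Gamma(Y_{sx},\K_2)$ and $\eta'\in\Gamma(Y_{sy},\K_2)$. Normalize tame symbols by $\partial_f\{f,u\}=u\bmod f$. For a prime element $f$ of $R$, we get $\partial_f\eta=1$ if $f\nmid x$. If $f$ has multiplicity $a>0$ in $x$, we get $\partial_f\eta=\partial_f\{x,y\}=y^a$. By unique factorization and the identity $\{f,f\}=\{f,-1\}$, we can write
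$$
\eta=\sum_{i<j}c_{ij}\{f_i,f_j\}+\sum_i\{f_i,u_i\}+(\text{symbols of units})
$$
in $K_2(\Frac R)$. Taking tame symbols gives \eqref{eq:relation}.
\end{proof}

\subsubsection*{The Noetherian case and positive characteristic}

\begin{prop}\label{prop:easy}
If $A$ is Noetherian or $k$ has characteristic $p>0$, then some bundle on $Y$ is not stably free.
\end{prop}

\begin{proof}
Suppose all bundles are stably free. Choose $\p$ minimal in $Z$, so that $\Omega$ is the punctured spectrum of $R$. By Lemma \ref{lem:support} we have $H_\p\neq0$. So Lemmas \ref{lem:koszul} and \ref{lem:symbols} apply, and $\sqrt{(x,y)}=\m$.

If $R$ is Noetherian, it has dimension $2$. Apply the order function of the one-dimensional local domain $R/f_i$ to \eqref{eq:relation} and sum over $i$. This gives the contradiction
$$
0=\sum_{i\neq j}c_{ij}\operatorname{length}R/(f_i,f_j)=\sum_{a_i>0}a_i\operatorname{length}R/(f_i,y)>0 .
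$$

It remains to show that $R$ is Noetherian in characteristic $p$. Descend $Y$ to a variety $Y_0$ over a finitely generated subfield $k_0$. Define $A_0,Z_0,R_0,\m_0,\Omega_0$ using $Y_0$ and the prime $\p\cap A_0$, and let $\kappa=R_0/\m_0$. The map $R_0\to R$ is faithfully flat. Hence $\Omega_0$ is the punctured spectrum of $R_0$, we have $H^1(\Omega_0,\O)\neq0$, and every bundle on $Y_0$ is trivial on $\Omega_0$.

Let $I\subset\m_0$ be finitely generated. Each class in $H^1(\Omega_0,\O)$ is killed by a power of $I$, so some non-zero class is killed by $I$. By the proof of Lemma \ref{lem:koszul}, $I$ lies in a proper ideal with two generators. Therefore $\dim_\kappa\m_0/\m_0^2\leq2$.

Let $N$ be the transcendence degree of $k_0(Y_0)$ over ${\mathbb F}_p$. The direct image of $\O_{Y_0}$ under absolute Frobenius is a vector bundle of rank $p^N$. So $R_0$ is free of that rank over $R_0^p$, and $R_0/\m_0^{[p]}$ has dimension $p^N$ over $\kappa^p$. The maximal ideal of this Artinian ring has two generators, both with zero $p$-th power, so its length is at most $p^2$. Thus $[\kappa:\kappa^p]\geq p^{N-2}$. It follows that $\kappa$ has transcendence degree at least $N-2$ over ${\mathbb F}_p$, hence at least $d-2$ over $k_0$.

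Choose $t_1,\dots,t_{d-2}\in A_0$ with algebraically independent residues over $k_0$. Then $R_0$ is a localization of the ring of regular functions on the generic fiber of $t:Y_0\to\A^{d-2}$. By Zariski's theorem, the regular functions on a normal quasi-affine surface over a field form a finitely generated algebra \cite{Za,Na}. So $R_0$ is essentially of finite type over $k_0$. Hence $R$, being a localization of $R_0\otimes_{k_0}k$, is Noetherian.
\end{proof}

\section{Intersection numbers at a non-Noetherian boundary point}\label{s:main}

The remaining cases of Theorem \ref{thm:main}(i)--(iii) rest on the following statement.

\begin{prop}\label{prop:key}
Suppose $k$ is uncountable and algebraically closed, $\Supp H=Z$, and every $E_\xi$ is projective. Then no $E_\xi$ with $\xi\neq0$ is stably free.
\end{prop}

We assume these hypotheses until the proposition is proved.

\begin{lem}\label{lem:zero}
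Every $\p\in Z$ is a maximal ideal with residue field $k$.
\end{lem}

\begin{proof}
Since $Z=\Supp H$, it suffices to show that $C=A/\Ann(\xi)$ is integral over $k$ for each $\xi$. Suppose $h\in A$ has transcendental image in $C$. The $k$-vector space $C$ has countable dimension. Eigenvectors of $h$ with distinct eigenvalues are linearly independent, and so are those inverses $(h-\lambda)^{-1}$ that exist in $C$. Hence for some $\lambda\in k$ the element $h-\lambda$ is neither a zero divisor nor a unit in $C$.

Take a prime $\p$ containing $\Ann(\xi)$ and $h-\lambda$, and take $x,y$ as in Lemma \ref{lem:koszul}. Then $x,y,h-\lambda$ is a regular sequence in $\m$, so the quotient by it has projective dimension $3$. But its module of relations is free, since $\Syz(x,y,h-\lambda)$ is trivial. This is a contradiction.
\end{proof}

Fix $\xi\neq0$, a prime $\p$ in its support, and $x,y$ as in Lemma \ref{lem:koszul}. By Lemma \ref{lem:zero}, $\Omega$ is the punctured spectrum of $R$ and $\sqrt{(x,y)}=\m$.

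\subsubsection*{Valuations and a maximum principle}

Call an ideal of $R$ \emph{primary} if it is finitely generated with radical $\m$. A \emph{model} is the blow-up $M$ of a primary ideal $I$, with $\O_M(1)=I\O_M$. As a set, it is the union of $\Omega$ and its closed fiber $M_0$.

The ring $R$ is the filtered union of normal local subrings $B$, essentially of finite type over $k$ and dominated by $R$. Fix generators of $I$, and let $M_B$ be the blow-up of the ideal they generate in $B$. Then $M=\varprojlim M_B$. The closed fibers of the $M_B$ form a decreasing family of closed subschemes of one projective space over $k$, so they equal $M_0$ for large $B$. In particular $M_0$ is connected, by Zariski's connectedness theorem. Also, a line bundle on $M$ that is ample on $M_0$ has a globally generated power. Indeed, it descends to some $M_B$, where ampleness on the closed fiber implies ampleness \cite[Th\'eor\`eme 4.7.1]{EGA}.

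Let ${\mathcal V}$ be the set of semivaluations $v:R\to[0,\infty]$ that are positive on $\m$ and whose support $\q=v^{-1}(\infty)$ is not $\m$. Such a $v$ is a real valuation of the residue field of the point $\q\in\Omega$. So it has a center on $M_0$ for each model $M$.

Let $S$ be the space of valuations $w$ of $\Frac R$, of any rank, whose valuation ring $\O_w$ dominates $R$. It is quasi-compact in the Zariski topology and surjects onto each $M_0$. Each $w\in S$ gives $v_w\in{\mathcal V}$ by
\begin{equation}\label{eq:vw}
v_w(a)=\sup\bigl\{r\in\Q:\ w(a)\geq r\min(w(x),w(y))\bigr\}.
\end{equation}
The non-strict inequality in \eqref{eq:vw} and its reverse both define open subsets of $S$. Hence $w\mapsto v_w(a)\in[0,\infty]$ is continuous. For $a\in\m$ it has a positive lower bound, since a power of $a$ lies in $(x,y)$.

\begin{lem}\label{lem:max}
Let $\E$ be a bundle on a model $M$ whose dual is nef on $M_0$, and let $s\in\Gamma(\Omega,\E)$. For every $v\in{\mathcal V}$, the coordinates of $s$ in a local basis at the center of $v$ have non-negative value.
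\end{lem}

\begin{proof}
Let ${\mathfrak c}$ be the fractional ideal generated locally by $1$ and the coordinates of $s$. It is a quotient of $\O\oplus\E^\vee$. For large $N$, the sheaf $I^N{\mathfrak c}$ lies in $\O_M$ and is generated by finitely many elements of $R$. So there is a model $M'\to M$, the blow-up of a primary ideal $I'$, on which ${\mathfrak c}$ becomes $\O(D)$ with $D$ an effective Cartier divisor supported on $M'_0$. This line bundle is nef on $M'_0$.

For every $n\geq1$, the fractional ideal $I'\O(nD)$ is ample on $M'_0$, so a power of it is globally generated. Its sections lie in $\Gamma(\Omega,\O)=R$. Hence $v(I')-n\,v(D)\geq0$ for all $n$. As $v(I')$ is finite, $v(D)=0$.
\end{proof}

\subsubsection*{The ring $R$ has dimension two}

\begin{lem}\label{lem:joint}
Let $w\in S$, let $(a,b)$ be primary, and let $a',b'\in\m$ with $v_w(b')<\infty$. If $a/b$ and $a'/b'$ lie in $\O_w$, their residues are algebraically dependent over $k$.
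\end{lem}

\begin{proof}
Choose $L$ with $w(a^L),w(b^L)>w(b')$. Put $I=(a',b',a^L,b^L)$, and choose $N$ with $b^N\in(a,b)I$. For indeterminates $T=(\mu_0,\mu_1,\lambda_0,\dots,\lambda_3)$, set
$$
f=\mu_0a+\mu_1b,\qquad h=\lambda_0a'+\lambda_1b'+\lambda_2a^L+\lambda_3b^L .
$$
Let $K$ be an algebraic closure of $k(T)$. The variety $Y$ is defined over a countable subfield of $k$, and $K\cong k$ over that subfield. So $Y_K\cong Y$ as schemes, and all extensions of $\O$ by $\O$ on $Y_K$ are projective.

It follows that the relations among $f,b^N,h$ form a free module of rank $2$ over the localization of $A\otimes_kK$ at $\p\otimes_kK$. The cross product of a basis is a unit multiple of $(f,b^N,h)$, because on the open set corresponding to $\Omega$ both vanish nowhere and have the same kernel. This local ring is faithfully flat over $R(T)=R[T]_{\m[T]}$. So there are relations $s,s'\in R[T]^3$ with
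\begin{equation}\label{eq:minor}
s_2s_3'-s_3s_2'\in f\cdot R(T)^\times .
\end{equation}

Extend $v=v_w$ to polynomials in $T$ by taking the least value of a coefficient. We claim that every relation $s_1f+s_2b^N+s_3h=0$ in $R[T]$ satisfies $v(s_3)\geq v(f)$.

Let $M$ be the blow-up of $(a,b)I$. On a standard chart $\Spec C_\alpha$, the ideals $(a,b)$ and $I$ are generated by members $\pi$ and $\pi'$ of their given generating sets. Then $f/\pi$ is monic and linear in one of the $\mu_i$, and $h/\pi'$ is monic in one of the $\lambda_i$. Division by $f/\pi$ gives
$$
s_3=fq_\alpha+r_\alpha,\qquad q_\alpha\in\pi^{-1}C_\alpha[T],\quad r_\alpha\in C_\alpha[T],
$$
with $r_\alpha$ free of that $\mu_i$. Reducing the relation modulo $f/\pi$ shows that $\pi\pi'$ divides $r_\alpha h$. Since $h/\pi'$ is monic, $\pi$ divides $r_\alpha$.

On an overlap of charts, $(f/\pi)(q_\alpha-q_\beta)=(r_\beta-r_\alpha)/\pi$ has regular coefficients. Since $f/\pi$ is monic, so does $q_\alpha-q_\beta$. Fix a monomial in $T$, and let $\gamma_\alpha$ be its coefficient in $q_\alpha$. The cocycle $\gamma_\alpha-\gamma_\beta$ defines an extension of $\O_M$ by itself, and the vectors $(\gamma_\alpha,1)$ define a section of it over $\Omega$. Lemma \ref{lem:max} gives $v(q_\alpha)\geq0$ on a chart containing the center of $v$. So $v(s_3)\geq v(\pi)=v(f)$, as claimed.

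By the claim and \eqref{eq:minor}, one of $s_2,s_2'$ has value $0$. Call it $\varphi$. Then $\varphi\notin\m[T]$ and $\varphi b^N\in(f,h)$. The substitution
$$
\mu_1\mapsto-\mu_0a/b,\qquad\lambda_1\mapsto-(\lambda_0a'+\lambda_2a^L+\lambda_3b^L)/b'
$$
has coefficients in $\O_w$ and kills $f$ and $h$, hence kills $\varphi$. If $t,t'$ are the residues of $a/b,a'/b'$, we obtain $\bar\varphi(\mu_0,-\mu_0t,\lambda_0,-\lambda_0t',\lambda_2,\lambda_3)=0$ with $0\neq\bar\varphi\in k[T]$. So $t$ and $t'$ are algebraically dependent.
\end{proof}

\begin{lem}\label{lem:dim}
Every non-maximal prime of $R$ has height at most $1$.
\end{lem}

\begin{proof}
We first treat a non-maximal prime $\q$ containing an element $a$ such that some ideal $(a,b)$ is primary. Suppose $\q$ has height $\geq2$. Applying \eqref{eq:vw} to a valuation dominating $R/\q$ gives $v\in{\mathcal V}$ with support containing $\q$. Enlarge $\q$ to be this support. Then $0<v(b)<\infty$.

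Choose $z_1,\dots,z_d\in A$ that are \'etale coordinates at the point $\q\in Y$, with $z_1,z_2\in\q$. Write $dz_1\wedge\dots\wedge dz_d=\delta\omega$, where $\omega$ generates the canonical bundle and $\delta\in A\setminus\q$. There is a unique $k$-homomorphism $\tau:k(Y)\to k(Y)[[t_1,\dots,t_d]]$ that is the identity modulo $(t)$ and has $\tau(z_i)=z_i+\delta^2t_i$.

We check that $\tau(R)\subset R[[t]]$. On an affine open $Y'\subset Y$ with its own \'etale coordinates, Taylor expansion sends the vector $z$ to $z+D\sigma+Q(\sigma)$. Here $Q$ has order $\geq2$ and $\det D$ is a unit multiple of $\delta$. Put $\sigma=\delta\rho$ and $Q(\delta\rho)=\delta^2Q_1(\rho)$. The equation $D\sigma+Q(\sigma)=\delta^2t$ becomes $\rho=\delta D^{-1}(t-Q_1(\rho))$. Iteration solves it in power series over $\O(Y')$ without constant term. So $\tau(\O(Y'))\subset\O(Y')[[t]]$. Hence $\tau(A)\subset A[[t]]$, and we may localize.

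The reduction $\bar\tau:R\to(R/\q)[[t]]$ is injective, since up to rescaling it is Taylor expansion at a smooth point. For real $s>0$ and $\bar\tau(g)=\sum g_\alpha t^\alpha$, put
$$
w_s(g)=\min_\alpha\bigl(v(g_\alpha)+s|\alpha|\bigr).
$$
This is a real valuation in $S$. Let $e\geq1$ be the order of $\bar\tau(a)$. For large $s$, the minimum for $a$ is attained only in degree $e$, and the minimum for $b$ only in degree $0$. Choose such an $s$ with $w_s(a)=Lv(b)$ for a positive integer $L$.

Extend $v$ to an algebraic closure of $\Frac(R/\q)$, take $\varpi$ of value $s$, and let $\bar t_i$ be the residue of $t_i/\varpi$. These residues are algebraically independent over the residue field of $v$. The residue of $a/b^L$ is a non-zero form of degree $e$ in them, while that of $z_1/z_2$ is $\bar t_1/\bar t_2$. These two are algebraically independent, contradicting Lemma \ref{lem:joint}.

Now let $\q$ be any non-maximal prime of height $\geq2$, and let $a\in\q$ be a prime element. The case just treated, applied to $(x,y)$, shows that $\m$ is the only prime of height $\geq2$ containing $x$. So $a\nmid x$, and $(a,x)$ is primary. The same case, applied to $(a,x)$, now excludes $\q$.
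\end{proof}

Thus any two coprime elements of $\m$ generate a primary ideal. Every non-zero finitely generated ideal is principal, or a principal ideal times a primary one. Zariski's description of the space of valuations therefore gives $S=\varprojlim M_0$, the limit being over all models. In particular $S$ is connected.

\begin{lem}\label{lem:primitive}
Any $g,g'\in\Frac R$ satisfy a polynomial relation over $R$ in which some coefficient is a unit. Every $M_0$ is a curve.
\end{lem}

\begin{proof}
If there is no such relation, then $R[g,g']/\m R[g,g']$ is a polynomial ring in two variables. So $g,g'$ have algebraically independent residues for some $w\in S$. Write $g=a/b$ and $g'=a'/b'$ in lowest terms. None of $a,b,a',b'$ is a unit, because the residues are not in $k$. Hence $(a,b)$ and $(a',b')$ are primary, and $v_w(b')=v_w(a')<\infty$. This contradicts Lemma \ref{lem:joint}.

Applying this to affine coordinates on $M$ gives $\dim M_0\leq1$. If $M_0$ were a point, $M$ would be affine, hence equal to $\Spec R$. But a primary ideal is not principal.
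\end{proof}

\subsubsection*{The space $S$ has no loops}

\begin{lem}\label{lem:strong}
In Lemma \ref{lem:max}, $s$ extends to a section of the pull-back of $\E$ to some model $M'\to M$.
\end{lem}

\begin{proof}
The effective divisor $D$ in that proof has $v(D)=0$ for all $v\in{\mathcal V}$. To see that $D=0$, it suffices to show that on any model $M$, each closed point $z\in M_0$ is the center of some $v\in{\mathcal V}$.

Choose a hypersurface section $\Delta\subset M$ through $z$ that meets $M_0$ in a finite set. It has finitely many points in $\Omega$ as well, by Lemma \ref{lem:dim}. Suppose some $\eta\in\Delta\cap\Omega$ specializes to $z$. Apply \eqref{eq:vw} to a valuation of $k(\eta)$ centered at $z$. The center of the resulting $v\in{\mathcal V}$ lies in $\Delta\cap M_0$ and specializes to $z$, so it equals $z$.

Otherwise $z$ is an isolated point of $\Delta$ and defines a non-zero effective Cartier divisor $\Delta_z$. For large $B$ this is the pull-back of an effective Cartier divisor $\Delta'$ on $M_B$ that is finite over $B$. As $\Delta'$ is affine, the maps
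$$
H^1(M_B,\O((n-1)\Delta'))\to H^1(M_B,\O(n\Delta'))
$$
are surjective. These are Noetherian modules, so the maps are bijective for large $n$. Then all sections of $\O(n\Delta')|_{\Delta'}$ lift, and $\O(n\Delta')$ is globally generated. So $\O(n\Delta_z)$ is globally generated. This is impossible, as its sections lie in $R$.
\end{proof}

\begin{lem}\label{lem:tree}
Every continuous map from $S$ to a finite connected graph lifts to the universal cover of the graph.
\end{lem}

\begin{proof}
Let $\Pi$ be the fundamental group of the graph. The induced $\Pi$-torsor on $S$ is given by a locally constant cocycle on a finite cover by quasi-compact open sets. So it comes from a Zariski $\Pi$-torsor on some $M_0$. The finitely generated free group $\Pi$ embeds in $SL_2(k)$, since $k$ is not algebraic over a finite field. Let $\E_0$ be the associated bundle on $M_0$. It has trivial determinant and is trivial on each irreducible component.

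For large $N$, a general section of $\E_0(N)$ vanishes nowhere on the curve $M_0$. This presents $\E_0$ as an extension of $\O(N)$ by $\O(-N)$. Two linear forms with no common zero on $M_0$ give a cover of $M$ by two affine open sets. The \v Cech complex then shows that $H^1(M,\O(-2N))\to H^1(M_0,\O(-2N))$ is surjective. So $\E_0$ lifts to an extension $\E$ on $M$, with $\det\E\cong\O_M$.

On $\Omega$, the bundle $\E$ is an extension of $\O$ by $\O$, so it has a basis $s_1,s_2$. By Lemma \ref{lem:strong}, both sections extend over a model $M'\to M$. They form a basis there, because $s_1\wedge s_2\in\Gamma(\Omega,\O)^\times=R^\times$.

Thus $\E_0$ becomes trivial on $M'_0$. A trivialization is a $\Pi$-equivariant morphism from the covering of $M'_0$ to $GL_2$. The irreducible components of the covering are projective, so each connected component maps to a point. Since $\Pi$ acts freely on $GL_2(k)$, these components have trivial stabilizers. Hence the covering is trivial.
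\end{proof}

\subsubsection*{Approximate symmetry of intersection numbers}

Let $f_1,\dots,f_n$ be pairwise non-associate prime elements of $R$, with $n\geq2$. The sets
$$
S_i=\{w\in S:\ v_w(f_i)=\infty\}
$$
are closed. They are disjoint because each $(f_i,f_j)$ is primary. They are non-empty: compose the $f_i$-adic valuation with a valuation dominating $R/f_i$. Put $S_\infty=\bigcup S_i$. The numbers $m_{ij}$ below replace the lengths in the proof of Proposition \ref{prop:easy}.

\begin{prop}\label{prop:symmetry}
For every $\varepsilon_0>0$ there is a finitely supported probability measure $\mu$ on $S_\infty$ such that the numbers
$$
m_{ij}=\sum_{w\in S_i}\mu_w\,v_w(f_j)\qquad(i\neq j)
$$
satisfy $|m_{ij}-m_{ji}|\leq\varepsilon_0$.
\end{prop}

Let $V\subset\R^n$ be the Euclidean space of vectors with coordinate sum zero. Let $p_i\in V$ be the orthogonal projection of the standard basis vector ${\bf e}_i$. Define a continuous map $\Phi$ from $S$ to the simplex with vertices $p_i$ by
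$$
\Phi(w)=\frac{\sum_jv_w(f_j)\,p_j}{\sum_jv_w(f_j)}\quad(w\notin S_\infty),\qquad\Phi(S_i)=\{p_i\}.
$$
For an affine function $h$ on $V$ with all $h(p_j)\in\Z$, put $g_h=\prod_jf_j^{\,h(p_j)}$. Then
\begin{equation}\label{eq:monomial}
v_w(g_h)=h(\Phi(w))\sum_jv_w(f_j)\qquad(w\notin S_\infty).
\end{equation}
For every $w\in S$, the inequality $h(\Phi(w))>0$ implies $w(g_h)>0$.

\begin{lem}\label{lem:thin}
For rational linear forms $\ell,\ell'$ on $V$, the compact set $(\ell,\ell')(\Phi(S))\subset\R^2$ is nowhere dense.
\end{lem}

\begin{proof}
Otherwise it contains a closed disc with rational center $(t,t')$ that avoids the images of the $p_i$. On the preimage of this disc, $\sum_jv_w(f_j)$ is bounded by quasi-compactness. Put $g=g_{N(\ell-t)}$ and $g'=g_{N(\ell'-t')}$, with $N$ clearing denominators. By \eqref{eq:monomial} there are $w$ for which $v_w(g)$ and $v_w(g')$ are arbitrarily close to $0$ and linearly independent over $\Q$.

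Consider the relation given by Lemma \ref{lem:primitive}. Its terms with unit coefficient have pairwise distinct values close to $0$. The values of its other terms are bounded below by a positive constant. So exactly one term has least value, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:symmetry}]
For $w\in S_i$ put
$$
\theta(w)=\sum_{j\neq i}v_w(f_j)(p_i-p_j)\in V .
$$
This is continuous on $S_\infty$; let $\Theta$ be its maximal norm. Think of $\theta(w)$ as a force applied at the point $\Phi(w)$. If the total force $\sum\mu_w\theta(w)$ vanishes, we may replace each point of application $p_i$ by ${\bf e}_i$ in computing the total moment. This gives
\begin{equation}\label{eq:moment}
\sum_w\mu_w\,\Phi(w)\wedge\theta(w)=-\sum_{i<j}(m_{ij}-m_{ji})\,{\bf e}_i\wedge{\bf e}_j .
\end{equation}
We will find $\mu$ with zero total force and arbitrarily small total moment.

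\medskip
\emph{Step 1: a map to a tree.}
Fix $\delta>0$. Cover the unit sphere of $V$ by finitely many open rational simplicial cones, so thin that
\begin{equation}\label{eq:cone}
|a\wedge b|\leq\delta\langle a,b\rangle
\end{equation}
whenever $a,b$ lie in the closure of one cone. Choose $\gamma\in(0,\pi/2)$ so that, for each unit vector, one cone contains all non-zero vectors at angle $\leq\gamma$ from it. Let ${\mathcal L}$ be a finite set of pairwise non-proportional rational linear forms such that each cone is $\{\ell_1>0,\dots,\ell_{n-1}>0\}$ with $\ell_j\in\pm{\mathcal L}$.

Now fix $\varepsilon>0$. For each $\ell\in{\mathcal L}$ choose finitely many rational levels $t$, with consecutive gaps less than $\varepsilon$, extending beyond the range of $\ell$ on the simplex at both ends. Call the hyperplanes $\{\ell=t\}$ \emph{walls}. By Lemma \ref{lem:thin}, we can perturb the levels so that no point of $\Phi(S)$ lies on two walls and no $p_i$ lies on a wall.

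Choose $r>0$ so that the same holds for the slabs $\{|\ell-t|\leq r\}$. For each wall, truncate the function $(\ell\circ\Phi-t)/r$ to $[-1,1]$. Together these functions map $S$ continuously to the $1$-skeleton of a cube. By Lemma \ref{lem:tree}, this map lifts to $\psi:S\to G$, where the tree $G$ is the universal cover of the $1$-skeleton.

The set $\psi(S_\infty)$ consists of finitely many vertices. Let $\T$ be the subtree they span. Since $S$ is connected, $\T\subset\psi(S)$. Choose a root in $\T$ and orient all edges away from it. Each edge $e$ of $\T$ corresponds to a wall. Let $h_e=\pm(\ell-t)$ be its equation, signed to be positive at the far end of $e$, and let $\ell_e$ be the linear part of $h_e$.

\medskip
\emph{Step 2: a measure.}
We claim there is a finitely supported probability measure $\mu$ on $S_\infty$ with
\begin{equation}\label{eq:balance}
\sum_w\mu_w\theta(w)=0\quad\text{and}\quad\ell_e(F_e)\geq0\ \text{ for all edges $e$ of $\T$},
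\end{equation}
where $F_e$ is the sum of $\mu_w\theta(w)$ over those $w$ with $\psi(w)$ beyond $e$.

Suppose not. The quantities in \eqref{eq:balance} are averages of a continuous function from the quasi-compact space $S_\infty$ to a finite-dimensional vector space. By separation of convex sets, there are a linear form $\ell_0$ and numbers $b_e\geq0$ with the following property. For each vertex $P$ of $G$, put
$$
h_P=\ell_0+\beta+\sum_{e\in\T,\ P\text{ beyond }e}b_eh_e ,
$$
where $\beta$ is a constant. Then the linear part of $h_{\psi(w)}$ is negative on $\theta(w)$ for all $w\in S_\infty$. We may take $\ell_0$ and the $b_e$ rational. Choose $\beta\in\Q$ so that
\begin{equation}\label{eq:normalize}
\max_{w\in S_\infty}h_{\psi(w)}(\Phi(w))=0 .
\end{equation}
Scale so that all $h_P(p_j)$ are integers, and put $g_P=g_{h_P}$. There are only finitely many distinct $g_P$.

Let $\nu(w)$ be the maximum of $0$ and the values $w(g_P)$, where $P$ runs over the vertices of the smallest closed cell of $G$ containing $\psi(w)$. Suppose $w\in S_i$ attains the maximum in \eqref{eq:normalize}, and let $P=\psi(w)$. Then $h_P(p_i)=0$. So $v_w(g_P)$ is minus the linear part of $h_P$ evaluated on $\theta(w)$, and is positive. Thus $\nu(w)>0$. We obtain a contradiction by showing that $\nu$ is the value of a nef divisor supported on the closed fiber of a model.

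If $e$ runs from $P$ to $Q$, then $h_Q-h_P=b_eh_e$; along edges outside $\T$ the function $h_P$ does not change. Suppose $\psi(w)$ lies in the open star of a vertex $P$, and $Q$ is a neighbor of $P$ with $\psi(w)$ not interior to the edge $PQ$. Then $\Phi(w)$ is strictly on the side of the corresponding wall that belongs to $P$, so $w(g_P)\geq w(g_Q)$. Hence on the preimage of this open star, $\nu(w)$ is the maximum of $w(g)$ over one fixed list of functions: $1$, $g_P$, and the $g_Q$ for all neighbors $Q$.

Choose a model $M$ on which all ratios of the functions $1,g_P$ define morphisms to ${\mathbb P}^1$. Arrange also that each $z\in M_0$ has a neighborhood whose preimage in $S$ maps into one open star. Near $z$, one function $\phi_z$ of the corresponding list is a multiple of all the others. So $\nu(w)=w(\phi_z)$ for all $w$ centered near $z$.

Suppose the point $(f_i)\in\Omega$ specializes to $z$. Compose the $f_i$-adic valuation with a valuation centered at $z$ to get $w\in S_i$. By \eqref{eq:normalize}, the exponent of $f_i$ in $g_{\psi(w)}$ is at most $0$. Since $w(\phi_z)=\max(0,w(g_{\psi(w)}))$, the exponent of $f_i$ in $\phi_z$ is $0$. So, after shrinking neighborhoods, each $\phi_z$ is a unit off $M_0$. The ratios $\phi_z/\phi_{z'}$ are units at common points of $M_0$, being morphisms to ${\mathbb P}^1$ of value $0$ there. Thus the $\phi_z$ define an effective Cartier divisor $D$ supported on $M_0$, with $w(D)=\nu(w)$ for all $w$.

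Let $C$ be a component of $M_0$, and take $w$ centered at its generic point. Let $g$ be a function attaining the maximum that defines $\nu(w)$. Each $z\in C$ is the center of a specialization $w'$ of $w$, and $\psi(w')=\psi(w)$ because $G$ is Hausdorff. So $w'(\phi_z)\geq w'(g)$, which means that $\phi_z/g$ is regular at $z$. It is a unit at the generic point of $C$. Hence $1/g$ gives a non-zero section of $\O(D)|_C$, and $D$ is nef on $M_0$.

Lemma \ref{lem:strong}, applied to the section $1$ of $\O(-D)$ over $\Omega$, now gives $\nu=0$. This contradiction proves the claim.

\medskip
\emph{Step 3: the forces rarely change direction.}
Take $\mu$ as in \eqref{eq:balance}. Add to $\T$ an edge entering the root, with force $0$. For each $w$ in the support of $\mu$, add a \emph{terminal} edge leaving $\psi(w)$, with force $\mu_w\theta(w)$. At each vertex of $\T$, the incoming force is the sum of the outgoing forces.

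We mark some edges, working outward. Mark the edge entering the root and all terminal edges. For each marked non-terminal edge $e$, choose a unit vector $u_e$ with $F_e=|F_e|u_e$. If $e'$ is an edge of $\T$ and $e$ is the last marked edge before it, mark $e'$ exactly when
$$
\langle F_{e'},u_e\rangle<|F_{e'}|\cos\gamma .
$$
The force on a marked non-terminal edge $e$ is the sum of the forces on the first marked edges beyond it. Pair this identity with $u_e$ and sum over $e$. If $\Sigma$ denotes the sum of $|F_e|$ over marked non-terminal edges, we get $\Sigma\leq\Theta+\Sigma\cos\gamma$. So
\begin{equation}\label{eq:marked}
\sum_{e\text{ marked}}|F_e|\leq\Theta+\frac{\Theta}{1-\cos\gamma}.
\end{equation}
This bound does not depend on $\varepsilon$.

\medskip
\emph{Step 4: the moment is small.}
Each vertex $P$ of $\T$ determines a chamber of the arrangement of walls, and this chamber meets $\Phi(S)$. Let $e$ be the last marked edge before $P$. Choose, depending only on $e$, a cone $\{\ell_1>0,\dots,\ell_{n-1}>0\}$ containing all non-zero vectors at angle $\leq\gamma$ from $u_e$. Define $q_P\in V$ by letting $\ell_j(q_P)$ be the highest level of a wall $\{\ell_j=t\}$ below the chamber of $P$. At the far end of the terminal edge for $w$, put $q=\Phi(w)$.

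The closed chamber of $P$ lies within distance $C_1\varepsilon$ of $q_P$, where $C_1$ depends only on ${\mathcal L}$. The closed chambers of adjacent vertices meet, since $\T\subset\psi(S)$. So the increment $\Delta_e$ of $q$ along any edge of $\T$, or any terminal edge, has norm at most $2C_1\varepsilon$.

Let $e$ be unmarked with $F_e\neq0$. Both ends of $e$ use the same cone, and $F_e$ lies in that cone. If $\ell_e$ is none of the forms $\pm\ell_j$, then $\Delta_e=0$. If $\ell_e=\pm\ell_j$, the sign is $+$ by \eqref{eq:balance}. Then $\ell_j(\Delta_e)>0$, and the other $\ell_i$ vanish on $\Delta_e$. In both cases $\Delta_e$ lies in the closed cone. So \eqref{eq:cone} gives
$$
|\Delta_e\wedge F_e|\leq\delta\langle\Delta_e,F_e\rangle\qquad\text{for every unmarked edge $e$.}
$$

Summation by parts over the edges of $\T$ and the terminal edges gives
$$
\sum_w\mu_w\,\Phi(w)\otimes\theta(w)=\sum_e\Delta_e\otimes F_e .
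$$
By \eqref{eq:marked}, the sum of $|\Delta_e||F_e|$ over marked edges is at most $C_2\varepsilon$, with $C_2$ independent of $\varepsilon$. Taking traces, and using $|\Phi|\leq1$, shows that the sum of $\langle\Delta_e,F_e\rangle$ over unmarked edges is at most $\Theta+C_2\varepsilon$. Taking skew parts then gives
$$
\Bigl|\sum_w\mu_w\,\Phi(w)\wedge\theta(w)\Bigr|\leq\delta(\Theta+C_2\varepsilon)+C_2\varepsilon .
$$
Choose first $\delta$ and then $\varepsilon$ small, and apply \eqref{eq:moment}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Suppose our fixed $E_\xi$ is stably free. Take $f_i$ and $c_{ij}$ as in Lemma \ref{lem:symbols}, numbered so that $f_1\mid x$. Choose $C\geq1$ with $C^{-1}\leq v_w(f_j)\leq C$ for all $w\in S_i$ and $j\neq i$. Take $\mu$ as in Proposition \ref{prop:symmetry}, with $\varepsilon_0\leq1/(2nC)$.

We have $C^{-1}\mu(S_i)\leq m_{ij}\leq C\mu(S_i)$, and some $S_i$ has mass at least $1/n$. Approximate symmetry gives $\mu(S_1)\geq1/(2nC^2)$. Also $v_w(y)\geq C^{-1}$ on $S_1$. Apply $v_w$ to \eqref{eq:relation} for $w\in S_i$, and sum against $\mu$. We obtain
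$$
\sum_{i<j}c_{ij}(m_{ij}-m_{ji})=\sum_{a_i>0}a_i\sum_{w\in S_i}\mu_wv_w(y)\geq\frac1{2nC^3}.
$$
The left side is at most $\varepsilon_0\sum_{i<j}|c_{ij}|$. For small $\varepsilon_0$ this is a contradiction.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:main} (i)--(iii)}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii), (iii)]
Suppose first that $\Supp H=Z$, which holds when $Y=X/U$ by Lemma \ref{lem:support}. Then $H\neq0$. Either some $E_\xi$ is not projective, or Proposition \ref{prop:key} applies. In both cases some $E_\xi$ is not stably free, and the bundles $E_\xi\oplus\O^r$ are non-trivial for all $r\geq0$. If $\Supp H\neq Z$, use instead the rank $d$ bundle of Lemma \ref{lem:support}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
By Proposition \ref{prop:easy} we may assume $k$ is uncountable of characteristic $0$. Suppose all bundles on $Y$ are stably free. A bundle on $Y_{\bar k}$ is defined over a finite Galois extension of $k$, and is a summand of the base change of its direct image on $Y$. So it is projective. By Lemma \ref{lem:support}, the non-affine variety $Y_{\bar k}$ satisfies the hypotheses of Proposition \ref{prop:key}. In particular there is a non-zero $\xi\in H^1(Y,\O_Y)$. The bundle $E_\xi$ is stably free on $Y$, hence on $Y_{\bar k}$, contradicting that proposition.
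\end{proof}

Corollary \ref{cor:main} follows from (i) and the affine case recalled in the introduction.

\section{Lower bounds in rank two}\label{s:moduli}

When a boundary component of codimension $2$ is visible in a closure of finite type, a direct construction gives large families.

\begin{prop}\label{prop:moduli}
Let $Y$ be open in a normal quasi-affine variety $\overline Y$ of dimension $\geq3$ over any field. If $\overline Y\setminus Y$ has an irreducible component of codimension exactly $2$, then the conclusion of Theorem \ref{thm:main}(iv) holds for $Y$.
\end{prop}

\begin{proof}
Take a system of parameters $x,y$ at the generic point of that component. By normality, $\overline Y$ is Cohen--Macaulay there. So the component has a closed point $z$ such that $B=\O_{\overline Y,z}$ is Cohen--Macaulay, contains $x,y$, and
$$
Y_B:=Y\times_{\overline Y}\Spec B=\Spec B\setminus V(x,y).
$$
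Extend $x,y$ to a regular sequence $x,y,h$ in the maximal ideal of $B$. Since $\overline Y$ is quasi-affine, we may take all three to be regular on $\overline Y$. For the same reason $H^1(Y_B,\O)$ is a localization of $H^1(Y,\O)$. Choose $\xi\in H^1(Y,\O)$ restricting to a unit multiple of the \v Cech class $1/(x^{m+1}y)$.

Put $h_t=h+t_1x+\dots+t_mx^m$. Let $\E$ be the extension of $\O$ by $\O$ on $Y\times\A^m$ with class $h_t\xi$. For $t\in k^m$, the module $N_t=\Gamma(Y_B,\E_t)$ is isomorphic to the module of relations of the regular sequence $x^{m+1},y,h_t$. The Koszul complex gives
$$
\operatorname{Ext}^1_B(N_t\oplus B^{r-2},B)\cong B/(x^{m+1},y,h_t).
$$
So the bundle $\E_t\oplus\O^{r-2}$ determines the ideal $(x^{m+1},y,h_t)$.

If $t\neq t'$ gave the same ideal, it would contain $h_t-h_{t'}$, which is a unit times $x^i$ with $i\leq m$. This is impossible, since $x$ is neither a unit nor a zero divisor in $B/(y,h_t)$. Over a field $K\supset k$, the same argument applies at a point of $\overline Y_K$ above $z$, because flat local maps preserve regular sequences. Thus $\E\oplus\O^{r-2}$ is the required family.
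\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iv)]
Let $B$ be the local ring of $\overline Y$ at the generic point of the component given by (B). If $\dim B\geq3$, then $H^1(-,\O)$ vanishes on the punctured spectrum of the regular ring $B$. As in Lemma \ref{lem:support}, the punctured spectrum would then be closed in the affine scheme $X\times_{\overline Y}\Spec B$, which is absurd. So the component has codimension $2$.

Suppose $d=2$. Over $\bar k$ the boundary then has an isolated point $z$, and $Y'=Y_{\bar k}\cup\{z\}$ is a smooth connected non-proper surface. For a prime $\ell$ invertible in $k$, consider the exact sequence of \'etale cohomology groups
$$
H^3(Y_{\bar k},\Z/\ell)\to H^4_z(Y',\Z/\ell)\cong\Z/\ell\to H^4(Y',\Z/\ell)=0 .
$$
The first group vanishes by $\aone$-contractibility, a contradiction. So $d\geq3$, and Proposition \ref{prop:moduli} applies.
\end{proof}

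In particular, each fourfold constructed in \cite[Corollary 3.1]{AD2} has families of rank $2$ bundles of every dimension.

\section{Some comments on the remaining cases}\label{s:comments}

\begin{rem}
We have not proved Corollary \ref{cor:main} over countable fields of characteristic $0$. A counterexample would have a non-Noetherian ring of regular functions, and would acquire non-trivial bundles over every uncountable extension field. The obstacle lies in Lemmas \ref{lem:zero} and \ref{lem:joint}, which use very general members of families of bundles.
\end{rem}

\begin{rem}
Parts (i)--(iii) of Theorem \ref{thm:main} use contractibility only through geometric connectedness and the vanishing \eqref{eq:vanish} for $Y$ and $Y_{\bar k}$. The punctured plane, which has $H^1(-,\K_2)=\Z$, shows that the second vanishing cannot be dropped.
\end{rem}

\begin{rem}
We do not know whether the bound $d$ in (ii) can be replaced by $2$ for varieties that are not unipotent quotients. Nor do we know whether the arbitrarily large families of (iv) exist without any hypothesis on the boundary.
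\end{rem}

\end{document}
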